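\documentclass{amsart}

\usepackage{amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\MIN}{\textsc{min}}
\newcommand{\MAX}{\textsc{max}}
\newcommand{\Step}{\mathsf{Step}}
\newcommand{\Merge}{\mathsf{Merge}}
\newcommand{\Solve}{\mathsf{Solve}}
\newcommand{\set}[2]{\{#1\mid\,#2\}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}

\title[Stochastic games in $\exp(\tilde O(n^{1/3}))$ operations]{Perfect information stochastic mean payoff games can be solved in $\exp(\tilde O(n^{1/3}))$ arithmetic operations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Stochastic games, policy iteration, strongly subexponential algorithm, random sampling, tropical Radon theorem}

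\begin{document}

\begin{abstract}
Zero-sum stochastic games with perfect information are now known to be
solvable in time polynomial in the bit length of the data. If the number of
arithmetic operations may depend only on the number $n$ of states and the
number $m$ of actions, and nothing is assumed about the transition
probabilities, the best bound has remained exponential in $\sqrt n$ since the
1990s. We give a Las Vegas algorithm that solves every such game, discounted or
with mean payoff, in an expected number
$m(\log m)^2\exp(O(n^{1/3}(\log n)^{5/3}))$ of operations. The payments,
probabilities and discount factors are arbitrary real numbers, and no
recurrence condition is needed. The algorithm eliminates half of the states,
so that whole policies become actions of a smaller game. The tropical Radon
theorem then lets us treat the sets of improving policies met by the algorithm
as a decreasing sequence, which is exhausted by sampling faces of a cube.
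\end{abstract}

\maketitle

\section{Introduction}

\subparagraph{Motivation and earlier works}
A basic question about zero-sum stochastic games with perfect information is
how many arithmetic operations are needed to solve them, as a function of the
numbers of states and actions alone. Policy iteration gives a polynomial answer
under suitable restrictions. For a fixed discount factor, this is due to
Ye~\cite{ye} with one player, and to Hansen, Miltersen and Zwick~\cite{hmz}
with two. Akian and Gaubert~\cite{ag} obtained the same conclusion for mean
payoff games in which some state is reached in bounded expected time under all
policies. They also treated state dependent discount factors, when the spectral
radii of the policy matrices stay away from $1$. Without restrictions of this
kind, policy iteration can take exponentially many
steps~\cite{friedmann,fearnley10}.

Much has changed in 2026. Stochastic games were first solved in
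quasi-polynomial time~\cite{oai-qp,sf}. OpenAI~\cite{oai-lp} then gave strongly
polynomial algorithms for linear programming, which covers one player games,
and for deterministic mean payoff games; see also~\cite{comin}. The underlying
search approximates fixed points of sup-norm contractions in polynomial
time~\cite{fearnley26}, so that stochastic games with rational data can be
solved in polynomial time. For two player stochastic games, however, the number
of operations of these algorithms grows with the bit length of the transition
probabilities. Lu, Xiao and Fang~\cite{lxf} removed this dependence for games on
graphs with a fixed number $k$ of random positions. Their bound is a polynomial
of degree $O(2^k)$.

For unrestricted games, the best bounds independent of the numerical data that
we know of still come from the randomized pivoting rules of Kalai~\cite{kalai}
and of Matou\v sek, Sharir and Welzl~\cite{msw}. These were carried over to
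games by Ludwig~\cite{ludwig}, Bj\"orklund and Vorobyov~\cite{bv} and
Halman~\cite{halman}. Up to polynomial factors, they use
\begin{equation}\label{old-bound}
\exp\big(O(\sqrt{n\log m}\,)\big)
\end{equation}
operations for $n$ positions and $m$ actions, and $\exp(O(\sqrt n))$ operations
when each position has two actions. Later refinements~\cite{hz,zwick26} keep
the square root.

\subparagraph{Contribution}
We replace the square root by a cube root. We show that every perfect
information stochastic game with $n$ states and $m$ actions is solved exactly by
a Las Vegas algorithm, in an expected number
\begin{equation}\label{new-bound}
m(\log m)^2\exp\big(O(n^{1/3}(\log n)^{5/3})\big)
\end{equation}
of operations. This holds for discount factors depending on the state and the
actions (Theorem~\ref{th-disc}), and for the mean payoff, multichain games
included (Corollary~\ref{cor-mean}). The nonzero transition probabilities may
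be arbitrarily small and of unrelated magnitudes. No return time, condition
number or genericity assumption is involved. The bound is not polynomial, and we
do not settle whether a strongly polynomial algorithm exists.

The proof has three ingredients. First, we observe the game only on one half of
the states. A policy on the other half then becomes part of an action. There are
exponentially many such actions, which we index by the vertices of a cube. By
solving a game on the eliminated half, one can decide whether a face of this
cube contains an action that improves on a given value vector.

Secondly, policy iteration produces value vectors whose sets of improving
actions need not be nested. Two vectors can be combined into a single one that
carries the information of both, provided their errors are largest at the same
state. The algorithm does not know where the errors are largest. The tropical
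Radon theorem makes this knowledge unnecessary, at a quasi-polynomial cost
(Proposition~\ref{prop-merge}). In effect, we may argue as if the sets of
improving actions were decreasing.

Thirdly, a decreasing sequence of subsets of a cube of dimension $D$ can be
exhausted using about $4^\kappa$ random faces of dimension $D-\sqrt{\kappa D}$.
The recursion on faces therefore has depth $O(\sqrt{D/\kappa})$, and the size of
the sample is paid for only once. Balancing the two gives the exponent $1/3$.
This part of the argument applies to arbitrary order preserving contractions
(Theorem~\ref{th-cube}), as does the analysis of policy iteration in~\cite{ag}.

Several tools are borrowed. We use the reweighting algorithm of
Clarkson~\cite{clarkson}, the sampling lemma in the form of G\"artner and
Welzl~\cite{gw}, and the tropical Radon theorem, for which we refer to Gaubert
and Meunier~\cite{gm}. Iterated Radon points were used to approximate classical
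centerpoints in~\cite{cemst}, and Miller and Sheehy~\cite{ms} showed that each
iteration doubles a certified depth. Proposition~\ref{prop-merge} follows their
doubling scheme, which also recalls the counters of~\cite{calude}. Splitting the
coordinates of a contraction into blocks is the basis of the decomposition
theorem of~\cite{cly}. We prove the forms of these tools that we need. The
algorithms of 2026 are not used in the proof of~\eqref{new-bound}.

Section~\ref{sec-games} recalls the games and fixes the model of computation.
Section~\ref{sec-algo} describes the algorithms, and Section~\ref{sec-main}
states the bounds. The remaining sections contain the proofs.

\section{Zero-sum stochastic games with perfect information}\label{sec-games}

\subsection{Discounted and mean payoff games}
The state space is $[n]=\{1,\dots,n\}$. In state $i$, player \MIN\ selects an
action $a$ in a finite nonempty set $A_i$. Player \MAX, who sees $a$, selects
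$b$ in a finite nonempty set $B_{ia}$. Then \MIN\ pays $r_i^{ab}$ to \MAX, and
the state becomes $j$ with probability $P_{ij}^{ab}$. We write $m$ for the
number of triples $(i,a,b)$. Games on graphs whose positions belong to \MIN, to
\MAX\ or to chance are special cases.

In the \emph{discounted game}, each triple has a discount factor
$\gamma(i,a,b)\in[0,1)$. Each payment is multiplied by the discount factors of
all earlier stages, and the payoff is the expected sum. In the \emph{mean payoff
game}, the payoff is the upper limit of the expected average payment over the
first $T$ stages, as $T\to\infty$. A \emph{policy} of \MIN\ assigns to each $i$
an action in $A_i$. A policy of \MAX\ assigns to each $(i,a)$ an action in
$B_{ia}$. To \emph{solve} a game is to compute its value for every initial
state, together with an optimal policy for each player.

\subsection{Dynamic programming operators}
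Put $M_{ij}^{ab}=\gamma(i,a,b)P_{ij}^{ab}$. A discounted game amounts to a
family of payments $r_i^{ab}$ and of nonnegative rows $(M_{ij}^{ab})_j$ with
sums less than $1$. Its value is the unique fixed point $v$ of the Shapley
operator
\begin{equation}\label{shapley}
f_i(x)=\min_{a\in A_i}\max_{b\in B_{ia}}
\Big(r_i^{ab}+\sum_{j}M_{ij}^{ab}x_j\Big),\qquad i\in[n].
\end{equation}
The actions attaining the minima and maxima at $v$ form optimal
policies~\cite{shapley}. We shall also use the following classical
fact~\cite{blackwell,ll}.
\begin{itemize}
\item[(B)] A pair of policies that is optimal for all constant discount factors
$\gamma$ close enough to $1$ is optimal for the mean payoff. If $v^\gamma$ is
the discounted value, the mean payoff value is
$\lim_{\gamma\to1}(1-\gamma)v^\gamma$.
\end{itemize}

Inequalities, minima and maxima of vectors are understood entrywise, and $x+t$
is obtained by adding the scalar $t$ to every entry of $x$. Fix
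$\lambda\in[0,1)$. We say that $g:\R^N\to\R^N$ is a \emph{discounted map}, with
rate $\lambda$, if it is order preserving and
\[
g(x+t)\le g(x)+\lambda t\qquad\text{for all }x\in\R^N,\ t\ge0 .
\]
The operator~\eqref{shapley} is of this kind, with $\lambda$ the largest row
sum. The class is stable under finite minima and maxima. It is also stable under
replacing $g$ by $x\mapsto-g(-x)$, so every statement below about minima has a
counterpart about maxima. A discounted map is a sup-norm contraction, and thus
has a unique fixed point $v$. Iterating $g$ shows that
\begin{equation}\label{comparison}
g(x)\ge x\implies x\le v,\qquad\qquad g(x)\le x\implies x\ge v .
\end{equation}

\subsection{Model of computation}
An \emph{operation} is an addition, subtraction, multiplication, division or
comparison, or the drawing of a uniform random integer in a given range. All our
algorithms are of Las Vegas type. They stop almost surely, their output is
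always exact, and we bound their expected cost on the worst input. Logarithms
written $\log$ are in base $2$, and all implied constants are absolute.

\section{Policy iteration on lists: presentation and preliminary properties}
\label{sec-algo}

\subsection{Assumptions and notation}\label{sec-not}
Let $\Sigma$ be a finite set, whose elements we call \emph{labels}. For each
$\sigma\in\Sigma$, let $f^\sigma$ be a discounted map of $\R^N$. For a nonempty
$X\subset\Sigma$, we put
\[
f^X=\min_{\sigma\in X}f^\sigma,
\]
and we denote by $v^X$ the fixed point of $f^X$. The minimum may be attained by
different labels in different coordinates. The problem is to compute $v^\Sigma$.
When $\cL$ is a list of subsets of $\Sigma$, we write $v^\cL$ for the fixed point
associated to their union.

The set of labels \emph{improving} on $y\in\R^N$ at the coordinate $j$ is
\[
W_j(y)=\set{\sigma\in\Sigma}{f_j^\sigma(y)<y_j}.
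\]
We say that $X$ \emph{violates} $y$ if $X$ meets $W_j(y)$ for some $j$. For
nonempty sets, the definitions and~\eqref{comparison} give:
\begin{align}
&\text{if }X\subset X',\text{ then }v^X\ge v^{X'}\text{ and $X$ does not violate }v^{X'};
\label{mono}\\
&\text{if $X$ does not violate $y$, then }y\le v^X.\label{stop}
\end{align}

\subsection{Explicit lists}
A coordinatewise minimum in $\R^N$ is determined by at most $N$ of its terms.
This makes the sampling methods of linear programming available.

\begin{lemma}[Sampling lemma, see~\cite{clarkson,gw}]\label{lem-sampling}
Let $X_0\subset\Sigma$ be nonempty. Let $X_1,\dots,X_{S+1}$ be independent and
identically distributed random subsets of $\Sigma$, possibly empty. Then
$X_{S+1}$ violates $v^{X_0\cup\dots\cup X_S}$ with probability at most
$N/(S+1)$.
\end{lemma}

Throughout, we put $\rho=4N^2+1$.

\begin{algo}[Clarkson's algorithm]\label{algo-clarkson}\

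\noindent\emph{Input}: A list $\cL$ of $M\ge1$ nonempty subsets of $\Sigma$, and
a routine computing $v^{\cL'}$ for sublists $\cL'$ with at most $\rho$ members.

\noindent\emph{Output}: The vector $v^\cL$.
\begin{enumerate}
\item Give weight $1$ to each member of $\cL$.
\item\label{draw} Draw $4N^2$ members independently, with probabilities
proportional to the weights. Let $\cL'$ consist of these and of the first member
of $\cL$. Compute $y=v^{\cL'}$.
\item Find the members of $\cL$ that violate $y$. If there are none, return $y$.
\item If they carry at most a fraction $1/(2N)$ of the total weight, double
their weights. In either case, go to Step~\ref{draw}.
\end{enumerate}
\end{algo}

\begin{prop}[see~\cite{clarkson}]\label{prop-clarkson}
Algorithm~\ref{algo-clarkson} returns $v^\cL$, after an expected number
$O(N\log(M+1))$ of iterations.
\end{prop}

\subsection{Merging value vectors}\label{sec-merge}
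When $\Sigma$ is too large to be listed, weights cannot be maintained. We shall
store the past in value vectors instead. For $j\in[N]$, define an order on
$\R^N$ by
\[
z\succeq_j y\iff z_j\le y_j\ \text{ and }\ z-z_j\ge y-y_j .
\]
The least upper bound of two vectors for this order is
\[
y\vee_j y'=\min(y_j,y'_j)+\max(y-y_j,\;y'-y'_j).
\]
We add a least element $\bot$, with $\bot\vee_j y=y$ and $W_j(\bot)=\Sigma$. A
\emph{context} is an element of $\R^N\cup\{\bot\}$.

\begin{lemma}\label{lem-order}
If $z\succeq_j y$, then $W_j(z)\subset W_j(y)$.
\end{lemma}

Thus $y\vee_jy'$ rules out, at the coordinate $j$, every label ruled out by $y$
or by $y'$. This is of use only at a coordinate where both $y-v^\Sigma$ and
$y'-v^\Sigma$ are largest. The next lemma provides a single vector that lies
above such a join at every coordinate.

\begin{lemma}[Tropical Radon theorem, see~\cite{gm}]\label{lem-radon}
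Given $y^0,\dots,y^N\in\R^N$, one can compute in $N^{O(1)}$ operations a vector
$z$ such that:
\begin{enumerate}
\item for each $j\in[N]$, there are $p<q$ with $z\succeq_jy^p$ and
$z\succeq_jy^q$;
\item $z\ge y^p$ for some $p$.
\end{enumerate}
Each entry of $z$ is a signed sum of at most $2N+1$ entries of the vectors
$y^p$.
\end{lemma}

The following recursion relies on a routine $\Step$, specified in
Section~\ref{sec-faces}. It takes a family $\cC=(\cC_j)_{j\in[N]}$ of finite
sets of contexts and returns a vector.

\begin{algo}[$\Merge(h,\cC)$]\label{algo-merge}\

\noindent\emph{Input}: An integer $h\ge0$ and a family $\cC$ as above.

\noindent\emph{Output}: A vector of $\R^N$.
\begin{enumerate}
\item If $h=0$, return $\Step(\cC)$.
\item For $q=0,\dots,N$ in turn, compute $y^q=\Merge(h-1,\cC^q)$, where
\[
\cC^q_j=\cC_j\cup\set{c\vee_jy^p}{c\in\cC_j,\ p<q},\qquad j\in[N].
\]
\item Return the vector $z$ given by Lemma~\ref{lem-radon} for $y^0,\dots,y^N$.
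\end{enumerate}
\end{algo}

To measure progress, let $\Pi_0,\Pi_1,\dots$ be properties of subsets of
$\Sigma$, each of which passes from a set to its subsets. We say that a vector
$y$ \emph{advances $\cC$ by $s$} if
\[
\Pi_g(W_j(c))\implies\Pi_{g+s}(W_j(c\vee_jy))
\qquad\text{for all }j\in[N],\ c\in\cC_j,\ g\ge0 .
\]

\begin{prop}\label{prop-merge}
Consider a run of $\Merge(h,\cC)$, with output $z$.
\begin{enumerate}
\item\label{merge-count} It calls $\Step$ exactly $(N+1)^h$ times. In each call,
the $j$-th set of contexts has at most $(N+1)^h|\cC_j|$ elements.
\item\label{merge-above} We have $z\ge y$ for some vector $y$ returned by
$\Step$.
\item\label{merge-double} If each call of $\Step$ returns a vector that advances
its argument by $1$, then $z$ advances $\cC$ by $2^h$.
\end{enumerate}
\end{prop}

\subsection{Lists of faces of a cube}\label{sec-faces}
Assume now that $\Sigma=\{0,1\}^d$, with $d\ge1$. A \emph{face} is a subset
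obtained by fixing some of the $d$ bits. The other bits are \emph{free}, and
their number is the dimension of the face. The \emph{hull} of a nonempty set is
the smallest face containing it. The maps $f^\sigma$ are accessed only through
two oracles.
\begin{itemize}
\item[(E)] Given a face $Q$ and a vector $y$, return $f^Q(y)$.
\item[(S)] Given a nonempty set $X$ of at most $\rho$ labels, return $v^X$.
\end{itemize}
A face $R$ meets $W_j(y)$ if and only if $f^R_j(y)<y_j$. Hence one call of (E)
decides whether $R$ violates $y$. Testing $R$ and its facets, we also find the
hull of $W_j(y)\cap R$, or learn that this set is empty, in at most $2d+1$
calls.

For a face $Q$, we define random faces $Q=R_0(Q)\supset R_1(Q)\supset\cdots$. To
obtain $R_{k+1}(Q)$, choose uniformly a free bit of $R_k(Q)$ and give it a
uniform random value. If there is no free bit, the face is left unchanged.

The parameters of the algorithm are
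\begin{gather*}
\Gamma=(N+1)^{\lceil\log(d+1)\rceil},\qquad \ell=\log\Gamma,\qquad
\kappa=\lceil(d\ell^2)^{1/3}\rceil,\\
\varepsilon=\frac{4^{-\kappa}}{4(d+1)},\qquad
S=\frac{2\rho N^2(d+1)\Gamma^2}{\varepsilon}.
\end{gather*}

\begin{algo}[$\Solve(\cU,D)$]\label{algo-solve}\

\noindent\emph{Input}: An integer $D\le d$, and a nonempty list $\cU$ of at most
$\rho$ faces, each of dimension at most $D$.

\noindent\emph{Output}: The vector $v^\cU$.
\begin{enumerate}
\item If $D\le4\kappa$, list the vertices of the faces of $\cU$ as singletons.
Apply Algorithm~\ref{algo-clarkson} to this list, using (S) for the sublists,
and return the result.
\item Otherwise, put $\Delta=\lfloor\sqrt{\kappa D}\rfloor$ and
$h=\lceil\log(\Delta+1)\rceil$. Call a face \emph{small} if its dimension is at
most $D-\Delta$, and \emph{large} if not.
\item\label{trial} Compute $z=\Merge(h,\cC)$, with $\cC_j=\{\bot\}$ for all $j$
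and with the routine $\Step$ below.
\item If no face of $\cU$ violates $z$, return $z$. Otherwise, go to
Step~\ref{trial}.
\end{enumerate}

\noindent\emph{The routine} $\Step(\cC)$:
\begin{itemize}
\item Start a list $\cL$ with one vertex of one face of $\cU$.
\item For each $j\in[N]$, $c\in\cC_j$, $Q\in\cU$ and $k\in\{0,\dots,\Delta\}$,
draw $S$ independent copies of $R_k(Q)$. For each copy $R$ such that
$W_j(c)\cap R$ is nonempty and has a small hull, append this hull to $\cL$.
\item Return $v^\cL$, computed by Algorithm~\ref{algo-clarkson}, using
$\Solve(\cdot,D-\Delta)$ for the sublists.
\end{itemize}
\end{algo}

The list $\cL$ is long, but each recursive call receives at most $\rho$ of its
members. This is why the sample size is not raised to the depth of the
recursion.

\section{Bounds on the number of operations}\label{sec-main}

\subsection{Minima of discounted maps indexed by a cube}
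Our first result makes no reference to games.

\begin{theorem}\label{th-cube}
Let $f^\sigma$, $\sigma\in\Sigma=\{0,1\}^d$, be discounted maps of $\R^N$. Then
$\Solve(\{\Sigma\},d)$ stops almost surely and returns the fixed point of
$\min_{\sigma}f^\sigma$. The expected total number of operations and of calls of
{\rm(E)} and {\rm(S)} is at most
\[
\exp\big(O(d^{1/3}\ell^{2/3}+\ell)\big),\qquad\text{where }
\ell=\lceil\log(d+1)\rceil\log(N+1).
\]
In particular, it does not depend on the rate $\lambda$.
\end{theorem}

\subsection{Discounted games}
For a game, both oracles can be realized by games with half as many states. This
leads to our main result.

\begin{theorem}\label{th-disc}
There is a Las Vegas algorithm that solves every discounted perfect information
stochastic game with $n\ge2$ states, $m$ actions and real data in an expected
number
\[
m(\log m)^2\exp\big(O(n^{1/3}(\log n)^{5/3})\big)
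\]
of operations. If the data are rational, of total bit length $L$, every number
computed has bit length at most $L\exp(O((\log n)^3))$.
\end{theorem}

Akian and Gaubert~\cite{ag} allow discount factors greater than $1$, and remove
them by a diagonal scaling. Their scaling can be combined with
Theorem~\ref{th-disc}, and the spectral radii then no longer need to stay away
from $1$. This is the only statement for which we use~\cite{oai-lp}.

\begin{coro}\label{cor-spectral}
Let the coefficients $M_{ij}^{ab}$ in~\eqref{shapley} be nonnegative, with
arbitrary row sums. Assume that the matrix selected by each pair of policies has
spectral radius less than $1$. Then the unique fixed point of $f$ can be computed
in an expected number $m^{O(1)}\exp(O(n^{1/3}(\log n)^{5/3}))$ of operations.
\end{coro}

\subsection{Mean payoff games}
Since Theorem~\ref{th-disc} is uniform in the discount factor, it passes to the
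limit. The mean payoff may depend on the initial state.

\begin{coro}\label{cor-mean}
There is a Las Vegas algorithm that solves every perfect information stochastic
mean payoff game with $n\ge2$ states, $m$ actions and real data within the
expected number of operations~\eqref{new-bound}. The policies it returns are
optimal for all constant discount factors close enough to $1$. For rational data
given by numerators and denominators, of total bit length $L$, the same can be
done with numbers of bit length at most $L\exp(O((\log n)^3))$.
\end{coro}

\section{Proof of the preliminary results of Section~\ref{sec-algo}}

\begin{proof}[Proof of Lemma~\ref{lem-sampling}]
Let $v$ be the fixed point associated to $X_0\cup\dots\cup X_{S+1}$. For each
$j\in[N]$, mark one index $s$ such that $X_s$ contains a label $\sigma$ with
$f_j^\sigma(v)=v_j$. If we omit an unmarked set $X_s$, with $s\ge1$, the fixed
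point is still $v$, and $X_s$ does not violate it. So there are at most $N$
indices $s\ge1$ for which $X_s$ violates the fixed point associated to the other
sets. By symmetry, each of the $S+1$ indices has this property with the same
probability.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-clarkson}]
Put $v=v^\cL$. Every vector $y$ of the algorithm satisfies $y\ge v$,
by~\eqref{mono}. If no member violates $y$, then $y=v$ by~\eqref{stop}.

By Lemma~\ref{lem-sampling}, the expected fraction of the weight carried by the
violators is at most $N/(4N^2+1)<1/(4N)$. By Markov's inequality, each iteration
stops or doubles some weights with probability at least $1/2$, whatever the past.

It remains to bound the number of doublings. As in the previous proof, there are
at most $N$ members of $\cL$ whose union $Z$ satisfies $v^Z=v$. If $y$ has a
violator, then $y\ge v$ and $y\ne v$, so $Z$ violates $y$ by~\eqref{stop}. After
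$t$ doublings, one of these members therefore has weight at least $2^{t/N}$. The
total weight is at most $M(1+1/(2N))^t\le Me^{t/(2N)}$. Since
$\ln2-1/2>1/6$, we get $t\le6N\ln M$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-order}]
We may assume $y\neq\bot$. Put $t=y_j-z_j$, so that $t\ge0$ and $y\le z+t$. If
$\sigma\in W_j(z)$, then
\[
f_j^\sigma(y)\le f_j^\sigma(z+t)\le f_j^\sigma(z)+t<z_j+t=y_j.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-radon}]
We use the tropical Cramer rule. For $p\in\{0,\dots,N\}$, let $\mu_p$ be the
maximum of $\sum_iy_i^{\pi(i)}$ over all bijections
$\pi:[N]\to\{0,\dots,N\}\setminus\{p\}$. This is an optimal assignment problem,
solved in $O(N^3)$ operations by the Hungarian method. Put $\mu=\max_p\mu_p$ and
\[
z=\max_p\,(y^p+\mu_p-\mu).
\]
Taking $p$ with $\mu_p=\mu$ gives $z\ge y^p$.

Fix $j$. Suppose that $p$ attains the maximum in the coordinate $j$. Then
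$z_j\le y^p_j$ and $z-z_j\ge y^p-y^p_j$, that is, $z\succeq_jy^p$. Let $\pi$
attain $\mu_p$, and let $q=\pi(j)$, so that $q\ne p$. Sending $j$ to $p$ instead
of $q$ gives a bijection that omits $q$. Hence
$\mu_q\ge\mu_p-y_j^q+y_j^p$, which shows that $q$ attains the maximum in the
coordinate $j$ too.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-merge}]
We argue by induction on $h$, the case $h=0$ being immediate.
Point~\ref{merge-count} follows from $|\cC_j^q|\le(N+1)|\cC_j|$, and
Point~\ref{merge-above} from the second property in Lemma~\ref{lem-radon}.

For Point~\ref{merge-double}, put $s=2^{h-1}$. By induction, each $y^q$ advances
$\cC^q$ by $s$. Let $c\in\cC_j$ be such that $W_j(c)$ satisfies $\Pi_g$. Choose
$p<q$ with $z\succeq_jy^p$ and $z\succeq_jy^q$. Since $c\in\cC_j^p$, the set
$W_j(c\vee_jy^p)$ satisfies $\Pi_{g+s}$. Since $c\vee_jy^p\in\cC_j^q$, the set
$W_j(c\vee_jy^p\vee_jy^q)$ satisfies $\Pi_{g+2s}$. Finally,
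$c\vee_jz\succeq_jc\vee_jy^p\vee_jy^q$. By Lemma~\ref{lem-order},
$W_j(c\vee_jz)$ is contained in the last set, so it satisfies $\Pi_{g+2s}$.
\end{proof}

\section{Proof of Theorem~\ref{th-cube}}

We show by induction on $D$ that $\Solve(\cU,D)$ stops almost surely and returns
$v^\cU$. For $D\le4\kappa$, this is Proposition~\ref{prop-clarkson}. Let
$D>4\kappa$. Then
\begin{equation}\label{delta}
1\le\tfrac12\sqrt{\kappa D}\le\Delta\le D/2,\qquad \Delta^2\le\kappa D .
\end{equation}
By induction, every call of $\Step$ returns the vector $v^\cL$ of its list. Each
member of $\cL$ lies in a face of $\cU$, so $v^\cL\ge v^\cU$. By
Proposition~\ref{prop-merge}, the vector $z$ computed in Step~\ref{trial}
satisfies $z\ge v^\cU$. If no face of $\cU$ violates $z$, then $z=v^\cU$
by~\eqref{stop}. The output is thus correct. We now prove that each execution of
Step~\ref{trial} succeeds with probability at least $1/2$, and then count
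operations.

\subsection{The measure of progress}
Put $\alpha=D/(D-\Delta)\le2$. Let $\Pi_0$ hold for every set. For
$1\le g\le\Delta+1$, let $\Pi_g(W)$ be the property
\[
\PP\big(W\cap R_{\Delta+1-g}(Q)\ne\emptyset\big)\le g\,\alpha^g\varepsilon
\qquad\text{for all }Q\in\cU .
\]
For $g>\Delta+1$, put $\Pi_g=\Pi_{\Delta+1}$. These properties pass to subsets.
As $g$ grows, they say that $W$ is missed by larger and larger random faces.

By convexity, $4^{-x}\le1-x$ on $[0,1/2]$. With~\eqref{delta}, this gives
$\alpha^\Delta\le4^{\Delta^2/D}\le4^\kappa$, hence
$(\Delta+1)\alpha^{\Delta+1}\varepsilon\le1/2$. Since $R_0(Q)=Q$ is not random,
\begin{equation}\label{final}
\Pi_{\Delta+1}(W)\implies W\cap Q=\emptyset\ \text{ for all }Q\in\cU .
\end{equation}

\begin{lemma}\label{lem-large}
Let $0\le g\le\Delta$ and $k=\Delta-g$. Let $W$ satisfy $\Pi_g$, and let
$Q\in\cU$. The probability that $W\cap R_k(Q)$ is nonempty and has a large hull
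is at most $g\,\alpha^{g+1}\varepsilon$.
\end{lemma}

\begin{proof}
If $g=0$, the face $R_k(Q)$ is itself small, and the probability is zero. Let
$g\ge1$, and condition on a value of $R_k(Q)$ for which the hull is large. Of the
at most $D$ free bits of $R_k(Q)$, more than $D-\Delta$ are free in the hull. The
next bit to be fixed is one of these with probability at least $1/\alpha$. Such a
bit takes both values on $W\cap R_k(Q)$, so in this case $W$ meets $R_{k+1}(Q)$.
The probability in the statement is therefore at most
$\alpha\,\PP(W\cap R_{k+1}(Q)\ne\emptyset)$. Since $k+1=\Delta+1-g$, the property
$\Pi_g$ gives the bound.
\end{proof}

\subsection{The probability of success}
Consider a call $\Step(\cC)$, with output $y$, and one of the tuples $(j,c,Q,k)$
that it examines. For a face $R$, let $H(R)$ be the hull of $W_j(c)\cap R$ if
this set is nonempty and its hull is small. Let $H(R)=\emptyset$ otherwise. Call
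the tuple \emph{good} if, for a fresh copy $R$ of $R_k(Q)$,
\[
\PP\big(H(R)\text{ violates }y\mid y\big)\le\varepsilon .
\]

Condition on everything that precedes the call, and on the faces drawn for the
other tuples. Let $X_0$ be the union of the initial vertex and of the hulls
appended for those tuples. If $R^1,\dots,R^S$ are the faces drawn for our tuple,
then $y$ is the fixed point associated to
$X_0\cup H(R^1)\cup\dots\cup H(R^S)$. This does not depend on the random choices
made while computing $y$. By Lemma~\ref{lem-sampling} and Markov's inequality,
the tuple fails to be good with probability at most $N/(\varepsilon S)$.

We have $(N+1)^h\le\Gamma$. By Proposition~\ref{prop-merge}, an execution of
Step~\ref{trial} makes at most $\Gamma$ calls of $\Step$, each examining at most
$N\Gamma\rho(d+1)$ tuples. The probability that some tuple is not good is thus
at most
\[
\frac{\rho N^2(d+1)\Gamma^2}{\varepsilon S}=\frac12 .
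\]

Assume that all tuples are good. We claim that the output $y$ of each call
$\Step(\cC)$ advances $\cC$ by $1$. Let $c\in\cC_j$, and suppose that $W=W_j(c)$
satisfies $\Pi_g$. By Lemma~\ref{lem-order}, the set $W'=W_j(c\vee_jy)$ is
contained in $W\cap W_j(y)$. If $g\ge\Delta+1$, it satisfies $\Pi_{g+1}=\Pi_g$.
Otherwise, let $k=\Delta-g$, $Q\in\cU$ and $R=R_k(Q)$. If $W'$ meets $R$, then
$W\cap R$ contains a label of $W_j(y)$. So either the hull of $W\cap R$ is large,
or $H(R)$ violates $y$. By Lemma~\ref{lem-large}, and since $(j,c,Q,k)$ is good,
\[
\PP\big(W'\cap R_k(Q)\ne\emptyset\big)\le g\,\alpha^{g+1}\varepsilon+\varepsilon
\le(g+1)\alpha^{g+1}\varepsilon .
\]
This is $\Pi_{g+1}(W')$, and the claim is proved.

By Proposition~\ref{prop-merge}, the vector $z$ advances the initial family by
$2^h\ge\Delta+1$. Since $\bot\vee_jz=z$, every set $W_j(z)$ satisfies
$\Pi_{\Delta+1}$. By~\eqref{final}, no face of $\cU$ violates $z$, and the
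algorithm stops. Hence Step~\ref{trial} is executed at most twice on average.
This completes the induction.

\subsection{The number of operations}
Let $C(D)$ be the supremum, over all inputs, of the expected number of operations
and oracle calls of $\Solve(\cU,D)$. Each of $N$, $d$, $\rho$ and $\kappa$ is at
most $\Gamma^{O(1)}$.

If $D\le4\kappa$, the list has at most $\rho\,16^\kappa$ members. By
Proposition~\ref{prop-clarkson}, $C(D)\le16^\kappa\Gamma^{O(1)}$.

If $D>4\kappa$, a call of $\Step$ builds a list of length
$M\le4^\kappa\Gamma^{O(1)}$, at a cost of the same form. Then
Algorithm~\ref{algo-clarkson} makes $O(N\log(M+1))\le\Gamma^{O(1)}$ iterations on
average. Each iteration costs $M\Gamma^{O(1)}$, plus one recursive call. There
are at most $2\Gamma$ calls of $\Step$ on average. The bound $C(D-\Delta)$ holds
for each recursive call conditionally on the past, so
\[
C(D)\le\Gamma^{O(1)}\big(4^\kappa+C(D-\Delta)\big).
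\]
By~\eqref{delta},
\[
\sqrt{D-\Delta}\le\sqrt D-\frac{\Delta}{2\sqrt D}\le\sqrt D-\frac{\sqrt\kappa}4 .
\]
Starting from $D=d$, the base case is thus reached after at most
$4\sqrt{d/\kappa}$ levels. It follows that
\[
\log C(d)=O\big(\kappa+\ell+\ell\sqrt{d/\kappa}\,\big)
=O\big(d^{1/3}\ell^{2/3}+\ell\big),
\]
by the choice of $\kappa$. This proves Theorem~\ref{th-cube}.\qed

\section{Elimination of states and proof of Theorem~\ref{th-disc}}

\subsection{The reduced operator}
Consider a discounted game with operator $f$, rate $\lambda$ and value $v$.
Partition its states into two nonempty sets $I$ and $J$, and write vectors as
$(x,u)\in\R^I\times\R^J$. For a fixed $x$, the map $u\mapsto f_J(x,u)$ is the
operator of a discounted game on $J$. This game has the same actions, and its
payments are $r_i^{ab}+\sum_{j\in I}M_{ij}^{ab}x_j$. Let $u(x)$ be its value. We
define the \emph{reduced operator} by
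\[
g(x)=f_I(x,u(x)).
\]

For a policy $\sigma$ of \MIN, let $g^\sigma$ be the reduced operator of the game
in which \MIN\ must follow $\sigma$. A \emph{reply} to $\sigma$ is a choice
$\beta_i\in B_{i\sigma(i)}$ for each state $i$. Let $g^{\sigma\beta}$ be the
reduced operator when both $\sigma$ and $\beta$ are imposed.

\begin{lemma}\label{lem-elim}\
\begin{enumerate}
\item\label{elim-fix} The map $g$ is discounted, with rate $\lambda$. Its fixed
point is $v_I$, and $v_J=u(v_I)$.
\item\label{elim-min} We have $g=\min_\sigma g^\sigma$ and
$g^\sigma=\max_\beta g^{\sigma\beta}$.
\item\label{elim-aff} Each $g^{\sigma\beta}$ is affine. Its matrix is
nonnegative, with row sums at most $\lambda$, and its coefficients can be
computed in $O(n^3)$ operations.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{comparison}, $u(x)$ is order preserving in $x$. For $t\ge0$, we have
$f_J(x+t,u(x)+t)\le u(x)+t$, so $u(x+t)\le u(x)+t$. Hence $g$ is order preserving
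and $g(x+t)\le f_I(x+t,u(x)+t)\le g(x)+\lambda t$. The equation $v=f(v)$ gives
$v_J=u(v_I)$ and $v_I=g(v_I)$.

Let $f^\sigma$ and $u^\sigma$ be the analogues of $f$ and $u$ when $\sigma$ is
imposed. From $f\le f^\sigma$ and~\eqref{comparison}, we get $u\le u^\sigma$,
then $g\le g^\sigma$. Given $x$, choose $\sigma$ attaining the minima
in~\eqref{shapley} at the vector $(x,u(x))$. Then $u^\sigma(x)=u(x)$ and
$g^\sigma(x)=g(x)$. The formula for $g^\sigma$ is proved in the same way.

If $\sigma$ and $\beta$ select the matrix $M$ and the payment vector $r$, then
\[
g^{\sigma\beta}(x)=r_I+M_{II}x+M_{IJ}(\mathrm{Id}-M_{JJ})^{-1}(r_J+M_{JI}x).
\]
The properties of the matrix follow from Point~\ref{elim-fix}.
\end{proof}

\subsection{Games with few actions}\label{sec-few}
Fix $n_0\ge2$. Call a game \emph{narrow} if it has at most $n_0$ states and each
of its sets $A_i$ and $B_{ia}$ has at most $125n_0^6$ elements. We describe a
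recursive algorithm for narrow games. Let $T(n)$ be the supremum of its expected
cost on those with at most $n$ states. With one state, the value is
$\min_a\max_br_1^{ab}/(1-M_{11}^{ab})$, so $T(1)\le n_0^{O(1)}$.

Let $2\le n\le n_0$, and take $|I|=\lceil n/2\rceil$. Put
$e=\lceil\log(125n_0^6)\rceil$ and $d=ne$. For each action set, fix a surjection
from $\{0,1\}^e$ onto it. A word of $\{0,1\}^d$ has one block of $e$ bits for each
state. It can thus be read as a policy of \MIN. Once a policy $\sigma$ is given,
it can also be read as a reply to $\sigma$. In both readings, the words of a face
describe exactly a Cartesian product, over the states, of nonempty sets of
actions.

We compute $v_I$ by two nested applications of Theorem~\ref{th-cube}. One more
game on $J$ then gives $v_J=u(v_I)$.

\subsubsection*{The outer application}
We use the maps $g^\sigma$, $\sigma\in\{0,1\}^d$, with $N=|I|$. By
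Lemma~\ref{lem-elim}, the fixed point of their minimum is $v_I$. For a face $Q$,
the same lemma shows that $\min_{\sigma\in Q}g^\sigma$ is the reduced operator of
the game in which \MIN\ is restricted to the actions described by $Q$. So a call
of (E) requires the solution of one narrow game on $J$.

A call of (S) gives policies $\sigma_1,\dots,\sigma_k$, with $k\le5n^2$, and asks
for the fixed point of $\min_{l}g^{\sigma_l}$. We answer it as follows.

\subsubsection*{The inner application}
For $w\in\R^{I\times[k]}$, put $\theta(w)_j=\min_lw_{jl}$. For
$\beta\in\{0,1\}^d$, define
\[
\phi^\beta_{jl}(w)=g_j^{\sigma_l\beta}(\theta(w)),\qquad(j,l)\in I\times[k],
\]
where $\beta$ is read as a reply to $\sigma_l$. The map $\theta$ is order
preserving and commutes with the addition of constants. Hence the $\phi^\beta$
are discounted maps, in dimension $N'=|I|k\le5n^3$.

Let $Y\subset\{0,1\}^d$ be nonempty, and let $x$ be the solution of
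\begin{equation}\label{restricted}
x_j=\min_{l\in[k]}\max_{\beta\in Y}g_j^{\sigma_l\beta}(x),\qquad j\in I .
\end{equation}
The vector $w$ with entries $w_{jl}=\max_{\beta\in Y}g_j^{\sigma_l\beta}(x)$
satisfies $\theta(w)=x$. It is therefore the fixed point of
$\max_{\beta\in Y}\phi^\beta$. For $Y=\{0,1\}^d$, Lemma~\ref{lem-elim} shows that
$x$ is the fixed point of $\min_lg^{\sigma_l}$, which is the vector we want. So
we apply to the maps $\phi^\beta$ the counterpart of Theorem~\ref{th-cube} for
maxima.

Here a call of (E) asks, for each $l$, for the reduced operator at $\theta(w)$ of
the game in which $\sigma_l$ is imposed and the replies are restricted to a face.
This requires $k$ narrow games on $J$. A call of (S) asks for the solution
of~\eqref{restricted} with $|Y|\le5(N')^2\le125n^6$. By Point~\ref{elim-aff} of
Lemma~\ref{lem-elim}, this is a narrow discounted game on $I$, whose data are
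computed in $n_0^{O(1)}$ operations.

\subsubsection*{The cost}
In both applications, $d=O(n\log n_0)$ and $\ell=O((\log n_0)^2)$. The bound of
Theorem~\ref{th-cube} is then at most
\[
\Lambda(n)=\exp\big(O(n^{1/3}(\log n_0)^{5/3}+(\log n_0)^2)\big).
\]
The oracles are realized by exact algorithms, whose expected costs are bounded
conditionally on the past. Therefore
\[
T(n)\le n_0^{O(1)}\Lambda(n)^2\big(1+T(\lceil n/2\rceil)\big).
\]
Starting from $n_0$, there are $\lceil\log n_0\rceil$ levels. The cube roots of
the successive numbers of states add up to $O(n_0^{1/3})$. The remaining terms
contribute $O((\log n_0)^3)$ to the exponent, which is of lower order. We obtain
\begin{equation}\label{narrow-bound}
T(n_0)\le\exp\big(O(n_0^{1/3}(\log n_0)^{5/3})\big).
\end{equation}

\subsection{Arbitrary numbers of actions}
Consider now any discounted game with $n$ states and $m$ actions, and take
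$n_0=n$. Fix a surjection from $[m]$ onto each action set. We reduce to narrow
games by two nested applications of Algorithm~\ref{algo-clarkson}.

A label $s\in[m]$ selects one action of \MIN\ in each state, and so defines a
discounted map of $\R^n$. The minimum of these $m$ maps is $f$. We apply
Algorithm~\ref{algo-clarkson} to the list of the $m$ singletons. On average, it
asks for the values of $O(n\log m)$ games in which $|A_i|\le5n^2$.

For such a game, we take as coordinates the at most $5n^3$ pairs $(i,a)$. A label
$s\in[m]$ now selects an action $b\in B_{ia}$ for each pair. It defines the
discounted map whose entry $(i,a)$ is
\[
w\mapsto r_i^{ab}+\sum_jM_{ij}^{ab}\min_{a'\in A_j}w_{ja'} .
\]
As for~\eqref{restricted}, finding the fixed point of a maximum of such maps
amounts to solving the game in which \MAX\ is restricted to the selected actions.
The counterpart of Algorithm~\ref{algo-clarkson} for maxima asks, on average, for
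$O(n^3\log m)$ such games. In these, $|B_{ia}|\le125n^6$, so they are narrow.

In both applications, an iteration costs $mn^{O(1)}$ operations besides the
solution of the subgame. With~\eqref{narrow-bound}, this gives the bound of
Theorem~\ref{th-disc} for computing the value. Optimal policies are read
from~\eqref{shapley} in $O(mn)$ further operations.

\subsection{The size of the numbers}\label{sec-size}
Let the data be rational. The \emph{size} of a number is its bit length in lowest
terms. The weights and counters have $n^{O(1)}\log m$ bits, so we consider only
the numbers that depend on the data.

Take one level of the recursion of Section~\ref{sec-few}, applied to a game whose
data have size at most $s$. By Cramer's rule, the coefficients of the maps
$g^{\sigma\beta}$ have size at most $n_0^{O(1)}s$, and so do the numbers met in
computing them by Gaussian elimination. In either application, every vector $v^X$
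is obtained from a linear system whose rows are rows of such maps. So its entries
have size at most $n_0^{O(1)}s$, however it was computed. This covers the outputs
of $\Solve$ and of $\Step$, and sizes do not accumulate along the recursion on
$D$.

By Lemma~\ref{lem-radon}, each of the $O(\log n_0)$ levels of $\Merge$ multiplies
sizes by at most $n_0^{O(1)}$. The same bound holds inside the Hungarian method,
which makes polynomially many additions and subtractions. A join
$y\vee_j y'\vee_j\cdots$ of any number of vectors has entries that are signed sums
of three of their entries. Hence all numbers at this level, including the data of
the games passed to the next level, have size at most
$s\exp(O((\log n_0)^2))$.

There are $\lceil\log n_0\rceil$ levels, and the reduction to narrow games only
deletes actions. All sizes are thus at most $L\exp(O((\log n)^3))$. This completes
the proof of Theorem~\ref{th-disc}.\qed

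\section{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor-spectral}]
Under the assumption on the spectral radii, there are a positive vector $\psi$
and $\lambda<1$ such that $\sum_jM_{ij}^{ab}\psi_j\le\lambda\psi_i$ for all
$(i,a,b)$. This is the scaling of~\cite[Section~4.2]{ag}. A large multiple of
$\psi$ solves the linear system
\[
\varphi\ge0,\qquad\varphi_i\ge1+\sum_jM_{ij}^{ab}\varphi_j\quad\text{for all }(i,a,b).
\]
By~\cite{oai-lp}, a solution of a feasible system of linear inequalities can be
found in a number of operations polynomial in its dimensions. Given a solution
$\varphi$, the coefficients $M_{ij}^{ab}\varphi_j/\varphi_i$ have row sums less
than $1$. With the payments $r_i^{ab}/\varphi_i$, they define a discounted game. A
vector $x$ is a fixed point of its operator if and only if $(\varphi_ix_i)_i$ is a
fixed point of $f$. We conclude by Theorem~\ref{th-disc}.
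\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-mean}]
We run the algorithm of Theorem~\ref{th-disc} with the constant discount factor
$1-\eta$, where $\eta$ is an indeterminate. Numbers are now rational functions of
$\eta$, kept in lowest terms. They are compared according to their values for
small positive $\eta$.

For each $t$, there are finitely many possible courses of the first $t$
operations. Together with their probabilities, they coincide with those obtained
for any sufficiently small real $\eta>0$. So the expected number of operations,
truncated at $t$, obeys the bound of Theorem~\ref{th-disc}, and we may let
$t\to\infty$. For the same reason, a finished run returns the discounted value
$v(\eta)$, and optimal policies, for all sufficiently small $\eta>0$. By (B),
these policies are optimal for the mean payoff. The mean payoff value is
$\lim_{\eta\to0}\eta v(\eta)$, which is read from the coefficients of $v(\eta)$.

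The argument of Section~\ref{sec-size} applies with the degree in $\eta$ in place
of the bit length. It bounds all degrees by $\exp(O((\log n)^3))$. An operation on
rational functions, including reduction by Euclid's algorithm, takes a number of
real operations polynomial in the degrees. This factor is absorbed
in~\eqref{new-bound}.

For rational data, we use instead an explicit value of $\eta$. Let $q$ be the
product of all denominators, and put
\[
K=3q\max\big(1,\max_{i,a,b}|r_i^{ab}|\big),\qquad H=2(n!\,K^n)^2,\qquad
\eta_0=\frac1{2H}.
\]
The payoff vector of a pair of policies solves a system
$q(\mathrm{Id}-(1-\eta)P)x=qr$. Each of its entries is thus a quotient of integer
polynomials in $\eta$, whose coefficients have absolute sum at most $n!\,K^n$. The
denominator does not vanish on $(0,1)$. The difference of two such quotients has
an integer numerator whose coefficients have absolute sum at most $H$. If this
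numerator is not zero, its term of lowest degree dominates the others on
$(0,\eta_0]$.

Hence every comparison between payoffs of pairs of policies has the same outcome
for all $\eta\in(0,\eta_0]$. Since a best response to a policy can be taken to be
a policy, a pair that is optimal for $\eta_0$ is optimal on the whole interval.
We find one by Theorem~\ref{th-disc}, noting that $\eta_0$ has bit length
$O(n(L+\log n))$. By (B), it is optimal for the mean payoff. The value is the mean
payoff of the Markov chain that it defines, which is obtained by linear algebra.
\end{proof}

\end{document}
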